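\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{MAIN}[THM]{Main theorem}
\newtheorem{LEMMA}[THM]{Lemma}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{EX}[THM]{Example}
\newtheoremstyle{numbered}{}{}{\normalfont}{}{\bfseries}{}{.5em}{\thmnumber{#2}.}
\theoremstyle{numbered}
\newtheorem{PAR}[THM]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\up}{{\textstyle\prod_{\uu}}}

\title{Nearby Cycles and Verdier Duality\\ for Collapsing Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

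\maketitle

{\footnotesize {\em Keywords:} Alexandrov spaces, collapsing, extremal subsets, constructible sheaves, nearby cycles, Verdier duality}

\section*{Abstract}

Given a Gromov--Hausdorff convergent sequence of compact Alexandrov spaces, each carrying a constructible complex, we construct a complex of sheaves on the limit which records the cohomology of the fibres of the collapse. We prove that it is constructible for the stratification by extremal subsets, that its formation commutes with Verdier duality, and that it raises cohomological degree by at most the drop in dimension. There is no restriction on the singularities of the limit. For sequences of closed manifolds this proves the duality of the fibrewise Euler characteristic conjectured by Alesker, and lifts it to the derived category.

\tableofcontents

\section*{Introduction}

\subsection*{The fibres of a collapse}

Let $X_i$ be compact Alexandrov spaces of dimension at most $n$ and curvature at least $-1$, for instance closed Riemannian manifolds, which converge to a compact space $X$. If all these spaces are smooth then $X_i$ is a fibre bundle over $X$ for large $i$, by a theorem of Yamaguchi \cite{Yam91}. In general no preferred map $X_i \to X$ is given. The substitute for the fibre over $x \in X$ is the ball $B(x_i,r)$, where $x_i \to x$, the radius $r$ is small, and $i$ is large in terms of $r$.

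Perelman \cite{Per97} showed that the weak homotopy type of these balls does not depend on $x$ if $X$ has no proper extremal subsets, and deduced a Serre exact sequence. Fujioka \cite{Fuj22a} obtained a cohomology spectral sequence under the same hypothesis, and extended these results to the individual strata of an arbitrary limit. Such theorems describe one stratum at a time.

\subsection*{Alesker's conjectures}

Alesker \cite{Ale18} proposed to treat a collapse like a degeneration of algebraic varieties. He considered the function
\[ F(x) = \lim_{i} \chi(B(x_i,r)) \qquad (r \text{ small}) \]
as an analogue of the nearby cycles. He conjectured that, along a subsequence, $F$ is a well-defined constructible function, and that for closed $n$-manifolds it satisfies
\[ \int_X F \, d\chi = \lim_i \chi(X_i), \qquad\qquad DF = (-1)^n F, \]
where $D$ is Verdier duality on constructible functions. The case of surfaces was worked out by Alesker, Katz and Prosanov \cite{AKP23}. The first formula, with the Euler characteristics of the fibres over the strata, is a theorem of Fujioka \cite{Fuj22b}. The conjectures of \cite{Ale18} on intrinsic volumes are not considered here.

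In algebraic geometry these formulas come from a complex of sheaves. That complex is constructible, it computes the cohomology of the generic fibre, it commutes with duality, and it satisfies a vanishing theorem (cf.\ \cite{Ill94}). We show that all four statements hold for Alexandrov spaces.

\subsection*{Nearby cycles}

Fix a field $k$ and a free ultrafilter $\uu$ on $\N$. Write $\up$ for the ultraproduct and $\KK = \up k$. If $k$ is finite then $\KK = k$. To complexes $\F_i$ of sheaves of $k$-vector spaces on the $X_i$ we attach a complex $\Psi(\F)$ of sheaves of $\KK$-vector spaces on $X$ (Definition~\ref{DEFPSI}). No maps $X_i \to X$ have to be chosen.

\vspace{0.2cm}

{\bf Main theorem \ref{MAINTHM}.} {\em Let $\F_i$ be a uniformly bounded sequence of constructible complexes on the $X_i$.
\begin{enumerate}
\item For $x_i \to x$ and all sufficiently small $r$ we have
\[ H^*(\Psi(\F)_x) = \up H^*(B(x_i,r); \F_i), \qquad H^*(X; \Psi(\F)) = \up H^*(X_i; \F_i). \]
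\item $\Psi(\F)$ is constructible for the stratification of $X$ by extremal subsets.
\item There is a canonical isomorphism $\Psi(\DD \F) \cong \DD \Psi(\F)$.
\item If the $\F_i$ are concentrated in degree $0$, then $\Psi(\F)$ is concentrated in the degrees $0, \dots, n - \dim X$.
\end{enumerate}}

\vspace{0.2cm}

In particular there is a Leray spectral sequence
\[ H^p(X; \HH^q \Psi(\F)) \Longrightarrow \up H^{p+q}(X_i; \F_i) \]
with constructible coefficients over an arbitrary limit. For closed oriented $n$-manifolds the complex $\Psi(k)$ is self-dual up to the shift $n$, and Alesker's duality follows (Corollary~\ref{CORALESKER}).

The geometric tools are borrowed. The descending induction in Section~\ref{SECCONSTR} is Perelman's \cite{Per97}. Section~\ref{SECFIN} rests on the critical point argument of Gromov \cite{Gro81}, combined with rescaling in the manner of Shioya and Yamaguchi \cite{SY00, Yam12}. For constant coefficients the finite dimensionality of the stalks follows from the known Betti number estimates, and for Riemannian $X_i$ a bound like that of part 4 was obtained by Kapovitch \cite{Kap05} using smooth Morse theory. To our knowledge the complex itself, its duality, and parts 2 and 4 for singular $X_i$ and arbitrary coefficients are new.

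\subsection*{Overview}

Section~\ref{SECREG} states the results from Alexandrov geometry that we use, and Section~\ref{SECTAME} proves two lemmas on sheaves. The nearby cycle complex is defined in Section~\ref{SECPSI}. In Section~\ref{SECFIN} a single induction on scales shows that its stalks are finite-dimensional and vanish in high degrees. Constructibility is proved in Section~\ref{SECCONSTR}, and duality in Section~\ref{SECDUAL}. Section~\ref{SECFUN} passes to Euler characteristics and gives examples.

\section{Regular maps and extremal subsets}\label{SECREG}

An Alexandrov space is a complete finite-dimensional length space of curvature at least $-1$ \cite{BGP92}. We write $\Sigma_p$ for the space of directions at $p$, and $d_A$ for the distance from a set $A$. A {\bf box} in $\R^l$ is a product of bounded intervals. The case $l=0$ is allowed throughout.

\begin{DEF}\label{DEFREG}
A function is {\bf admissible} if it is a finite sum $\sum_\alpha \varphi_\alpha \circ d_{A_\alpha}$, where the $A_\alpha$ are compact and the $\varphi_\alpha$ are smooth, nondecreasing and concave. It is considered away from the sets $A_\alpha$.

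A map $f = (f_1, \dots, f_l)$ with admissible components $f_a = \sum_\alpha \varphi_{a\alpha} \circ d_{A_{a\alpha}}$ is {\bf regular} at $p$ if
\begin{enumerate}
\item some direction at $p$ has positive derivative for all $f_a$, and
\item for $a \ne b$ we have $\sum_{\alpha,\beta} \varphi'_{a\alpha}\, \varphi'_{b\beta} \cos \angle_p(A_{a\alpha}, A_{b\beta}) < 0$.
\end{enumerate}
Here the derivatives are evaluated at the respective distances from $p$, and $\angle_p(A,B)$ is the least angle between shortest paths from $p$ to $A$ and to $B$. A regular map is {\bf incomplementable} at $p$ if there is no admissible $h$ such that $(f,h)$ is regular at $p$.
\end{DEF}

A point $z \ne y$ at which $d_y$ is not regular is called {\bf critical} for $y$.

\begin{DEF}
A closed subset $E$ is {\bf extremal} if, for every $q \notin E$, every local minimum point of $d_q|_E$ is critical for $q$.
\end{DEF}

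\begin{THM}[Perelman, Perelman--Petrunin, Kapovitch]\label{THMPERELMAN}
Let $X$ be an Alexandrov space and $p \in X$.
\begin{enumerate}
\item The function $d_p$ is regular on a punctured neighbourhood of $p$. If $X$ is compact and $E$ is extremal, then $d_E$ is regular on $\{0 < d_E < \varepsilon\}$ for some $\varepsilon > 0$.
\item If $f$ is regular at $p$, then $p$ has an open neighbourhood homeomorphic to a product $L \times I$ with an open box $I$, in such a way that $f$ is the projection and every extremal subset has the form $L' \times I$.
\item Let $f$ be regular and incomplementable at $p$. Then there are an open neighbourhood $K$ of $p$ on which $f$ is regular, an admissible function $h$ on $K$, an open box $I \supset f(K)$, a continuous function $H$ on $I$ and a number $a > 0$, such that $u := H \circ f - h$ has the following properties:
\begin{itemize}
\item $(f,u)$ is a proper map $K \to I \times [0,a)$;
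\item $S := \{u = 0\}$ contains $p$, and $f$ maps it homeomorphically onto $I$;
\item $(f,h)$ is regular on $K \setminus S$.
\end{itemize}
\item A compact $X$ has finitely many extremal subsets, and they are stable under unions and intersections. The point $p$ has a neighbourhood homeomorphic to the open cone over $\Sigma_p$, in which every extremal subset is empty or is the cone over an extremal subset of $\Sigma_p$.
\end{enumerate}
\end{THM}

See \cite{Per94}, \cite{PP94} and \cite[\S\S 6, 9]{Kap07}. For the formulation with all extremal subsets at once see also \cite{Fuj24}. That formulation is needed only for nonconstant coefficients and in Lemma~\ref{LEMEULER}.

We call $K$ a {\bf canonical neighbourhood}. It remains one if $I$ and $a$ are made smaller. By part 2, regular maps are open and have at most $\dim X$ components.

\begin{THM}[Perelman's soul theorem; see {\cite[\S 2]{SY00}}]\label{THMSOUL}
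A noncompact Alexandrov space $Y$ of nonnegative curvature contains a compact convex subset $P$ such that $d_P$ is regular on $Y \setminus P$. The ideal boundary $Y(\infty)$ satisfies
\[ \dim P + \dim Y(\infty) \le \dim Y - 1. \]
\end{THM}

\begin{LEMMA}[Gromov]\label{LEMGROMOV}
Let $X$ have dimension at most $n$ and curvature at least $-\lambda^{-2}$. Suppose that $z_1, \dots, z_N$ are critical for $y$, with $|yz_1| \le \lambda$ and $|yz_{j+1}| \le |yz_j|/2$. Then $N$ is bounded in terms of $n$.
\end{LEMMA}

\begin{proof}
Rescale so that $\lambda = 1$. Let $z, z'$ be two of the points, with $a = |yz| \le b/2$ and $b = |yz'|$. Let $\theta$ be the angle at $y$ between shortest paths to them. Toponogov's theorem at $z$ and at $y$ gives
\[ \cosh b \le \cosh a \cosh |zz'| \le \cosh a \,(\cosh a \cosh b - \sinh a \sinh b \cos\theta). \]
Hence $\cos \theta \le \tanh a / \tanh b < 2/3$. The number of directions in $\Sigma_y$ with such mutual angles is bounded in terms of $n$.
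\end{proof}

\section{Tame complexes}\label{SECTAME}

For sheaves we follow \cite{KS90}. All complexes are bounded, and $\DD$ denotes Verdier duality.

\begin{DEF}\label{DEFTAME}
The {\bf strata} of a compact Alexandrov space are the atoms of the Boolean algebra generated by its extremal subsets. A complex is {\bf constructible} if its cohomology sheaves are locally constant, of constant finite rank, on each stratum.

Let $g: W \to \R^l$ be a continuous map from a locally compact space. A complex $\F$ on $W$ is {\bf trivial along $g$} if every point has an open neighbourhood $L \times I$, with $I$ an open box and $g$ the projection, on which $\F$ is pulled back from $L$. A complex on an Alexandrov space is {\bf tame} if it is trivial along every regular map defined on an open subset.
\end{DEF}

\begin{PAR}\label{PARTAME}
Constructible complexes are tame, by Theorem~\ref{THMPERELMAN},~2 and \cite[Proposition 2.7.8]{KS90}. The dual of a tame complex is tame, because $\DD\, \mathrm{pr}^* \G \cong \mathrm{pr}^* (\DD \G)[l]$ for the projection $\mathrm{pr}: L \times I \to L$. Tameness is not affected by rescaling the metric.
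\end{PAR}

\begin{LEMMA}\label{LEMISOTOPY}
Let $g: W \to I$ be a proper map to an open box, and let $\F$ be trivial along $g$. Then $Rg_*\F$ has constant cohomology sheaves. In particular
\[ H^*(W; \F) \longrightarrow H^*(g^{-1}(C); \F) \]
is an isomorphism for every nonempty box $C \subset I$.
\end{LEMMA}

\begin{proof}
Let $v \in I$, and let $\varphi$ be a smooth function with $\varphi(v) = 0$ and $d\varphi(v) \ne 0$. By proper base change,
\[ (R\Gamma_{\{\varphi \ge 0\}} Rg_*\F)_v = R\Gamma(g^{-1}(v); R\Gamma_{\{\varphi \circ g \ge 0\}} \F). \]
A point of $g^{-1}(v)$ has a basis of neighbourhoods $L \times V$ on which $\F$ is pulled back from $L$, and for which $V$ and $V \cap \{\varphi < 0\}$ are contractible. By homotopy invariance, restriction from $L \times V$ to $L \times (V \cap \{\varphi < 0\})$ is an isomorphism on cohomology. So the right hand side vanishes.

Thus the microsupport of $Rg_*\F$ lies in the zero section, and the first claim follows from \cite[Proposition 5.4.5]{KS90}. The second follows by proper base change.
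\end{proof}

The next lemma is a classical argument going back to Wilder.

\begin{LEMMA}\label{LEMWILDER}
Let $\G$ be a complex on a locally compact space. Assume that every point has arbitrarily small compact neighbourhoods on which $\G$ has finite-dimensional cohomology. If $C$ and $C'$ are compact and $C \subset \operatorname{int} C'$, then $H^q(C'; \G) \to H^q(C; \G)$ has finite rank for all $q$.
\end{LEMMA}

\begin{proof}
We use induction on $q$, the claim being trivial for $q \ll 0$. Fix $C'$, and call $C$ good if it has a compact neighbourhood $Q \subset C'$ such that $H^q(C') \to H^q(Q)$ has finite rank. Every interior point of $C'$ has a good neighbourhood. So it suffices to show that the union of two good sets $C_1, C_2$ is good.

Take corresponding neighbourhoods $Q_1, Q_2$, and smaller compact neighbourhoods $Q_j' \subset \operatorname{int} Q_j$ of the $C_j$. A subspace of finite codimension in $H^q(C')$ restricts to zero on $Q_1$ and on $Q_2$. By the Mayer--Vietoris sequence its image in $H^q(Q_1 \cup Q_2)$ comes from $H^{q-1}(Q_1 \cap Q_2)$. The latter space has finite-dimensional image in $H^{q-1}(Q_1' \cap Q_2')$ by induction. Hence $H^q(C') \to H^q(Q_1' \cup Q_2')$ has finite rank.
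\end{proof}

\section{The nearby cycle complex}\label{SECPSI}

\begin{PAR}\label{PARDEG}
A {\bf degeneration} is a sequence of Alexandrov spaces $X_i$ of dimension at most $n$ together with a pointed Gromov--Hausdorff convergence to a space $X$. We realize the convergence by isometric embeddings into one proper metric space $M$, and form the locally compact {\bf total space}
\[ Z = (X \times \{\infty\}) \cup \bigcup_i (X_i \times \{i\}) \subset M \times (\N \cup \{\infty\}). \]
We have an open and a closed inclusion
\[ \coprod_i X_i \stackrel{j}{\longrightarrow} Z \stackrel{\iota}{\longleftarrow} X. \]
For $U \subset Z$ put $U_i = U \cap X_i$. Finitely many indices may always be discarded. If $X$ is compact we may therefore assume that $Z$ is compact. Noncompact limits occur only in Section~\ref{SECFIN}.
\end{PAR}

\begin{PAR}\label{PARLIFT}
Approximate the compact sets $A_\alpha \subset X$ in the Hausdorff metric by compact subsets of the $X_i$. This extends an admissible function on $X$ to a continuous function on a neighbourhood of its domain in $Z$, which is admissible on each $X_i$. We denote the extension by the same letter.

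{\em If $f$ is regular at $p \in X$, then it is regular at all points of $Z$ near $p$.} Indeed, limits of shortest paths are shortest paths, and angles are lower semicontinuous \cite{BGP92}. This gives condition 2 of Definition~\ref{DEFREG}. For condition 1, take the direction to be that of a unique shortest path from $p$ to a point $w$. Then use shortest paths to points $w_i \to w$ and the first variation formula.
\end{PAR}

\begin{PAR}
Let $\F = (\F_i)$ be a sequence of complexes of sheaves of $k$-vector spaces on the $X_i$. We always assume that their cohomology sheaves lie in a range of degrees independent of $i$. We call $\F$ {\bf uniformly bounded} if, in addition, the total dimensions of the cohomology of all stalks have a common bound.

Let the ring $\Lambda = k^{\N}$ act on $\F_i$ through the $i$-th coordinate. Then $\F$ is a complex of sheaves of $\Lambda$-modules on $\coprod_i X_i$. The field $\KK$ is the filtered colimit of the direct factors $k^A$ of $\Lambda$, for $A \in \uu$. So it is flat over $\Lambda$, and $\KK \otimes_\Lambda \prod_i V_i = \up V_i$.
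\end{PAR}

\begin{DEF}\label{DEFPSI}
The {\bf nearby cycle complex} of $\F$ is
\[ \Psi(\F) = \KK \otimes_\Lambda \iota^* Rj_* \F. \]
We write $\Psi$ if $\F$ is understood.
\end{DEF}

Cohomology of a compact set commutes with filtered colimits, and is the colimit of the cohomology of its neighbourhoods. For compact $C \subset X$ we thus have
\begin{equation}\label{EQBASIC}
H^*(C; \Psi) = \varinjlim_U \ \up H^*(U_i; \F_i),
\end{equation}
where $U$ runs through any basis of neighbourhoods of $C$ in $Z$. Since $\dim X_i \le n$, this shows that $\Psi$ is bounded.

For the rest of the article the $\F_i$ are tame.

\begin{LEMMA}\label{LEMLEVELS}
Let $A \subset X$ be compact and $d = d_A$. Assume that $d$ is regular on $\{\alpha \le d \le \beta\} \subset X$, where $0 < \alpha \le \beta$.
\begin{enumerate}
\item For large $i$, the cohomology sheaves of $Rd_*\F_i$ are constant on an open interval containing $[\alpha,\beta]$ which does not depend on $i$.
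\item Let $T$ be $[0,t]$, or $[t,t']$, or (if $X$ is compact) $[t,\infty)$, with $t, t' \in [\alpha,\beta]$. Then
\[ H^*(X \cap d^{-1}(T); \Psi) = \up H^*(X_i \cap d^{-1}(T); \F_i). \]
Within each of the three types, all restriction maps are isomorphisms.
\end{enumerate}
\end{LEMMA}

\begin{proof}
The function $d$ is proper on $Z$. By \ref{PARLIFT} there is an $\varepsilon > 0$ such that it is regular on $X_i \cap \{\alpha - \varepsilon < d < \beta + \varepsilon\}$ for large $i$. So part 1 follows from Lemma~\ref{LEMISOTOPY}. For part 2 apply (\ref{EQBASIC}) to the preimages of slightly larger intervals, and use part 1.
\end{proof}

\begin{PAR}\label{PARSTALK}
For $x \in X$ choose $r_x > 0$ such that $d_x$ is regular on $\{0 < d_x \le r_x\}$. Let $x_i \to x$ and $0 < r \le r' \le r_x$. By the lemma, restriction from $B(x_i,r')$ to $B(x_i,r)$ is an isomorphism on cohomology for large $i$, and
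\begin{equation}\label{EQSTALK}
H^*(\Psi_x) = H^*(\overline{B}(x,r); \Psi) = \up H^*(B(x_i,r); \F_i).
\end{equation}
The balls around two different sequences converging to $x$ are nested in each other after a small change of radius. So they have isomorphic cohomology for large $i$.
\end{PAR}

\section{Finiteness and vanishing}\label{SECFIN}

To compute a stalk of $\Psi$ we rescale the $X_i$ at the largest distance at which a critical point occurs. The following notion ensures that this can be repeated only finitely often.

\begin{DEF}
A point $p \in X$ of a degeneration has {\bf depth} $N$ if there are $t \in (0,1]$, points $p_i \to p$ and numbers $\lambda_i \ge 1$ such that the following holds for large $i$. The curvature of $X_i$ is at least $-\lambda_i^{-2}$, and for every $y \in B(p_i,t)$ there are points $z_1, \dots, z_N$, critical for $y$, with
\[ t \le |yz_j| \le \lambda_i, \qquad |yz_{j+1}| \le |yz_j|/2. \]
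\end{DEF}

Every point has depth $0$. By Lemma~\ref{LEMGROMOV} the depth is bounded in terms of $n$.

\begin{LEMMA}\label{LEMRESCALE}
Let $p$ have depth $N$, let $p_i \to p$, and put $V_i = H^*(B(p_i,r_p); \F_i)$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item Each $V_i$ embeds, as a graded vector space, into the cohomology of a stalk of $\F_i$.
\item There are $y_i \to p$ and $\rho_i \to 0$ such that $(\rho_i^{-1}X_i, y_i)$ converges to a space $(Y,o)$, and every point of $Y$ has depth $N+1$. For any free ultrafilter $\uu$ on the subsequence, the nearby cycle complex $\Psi^Y$ of this degeneration satisfies
\[ H^*(\overline{B}(o,R); \Psi^Y) \cong \up V_i \qquad \text{for all } R \ge 2, \]
compatibly with restriction.
\end{enumerate}
\end{LEMMA}

\begin{proof}
Let $t$ be as in the definition of depth. Choose $s > 0$ with $7s \le r_p$ and $12s \le t$. For $y \in \overline{B}(p_i,s)$ let $\rho(y)$ be the largest distance in $(0,6s]$ from $y$ to a point critical for $y$, and put $\rho(y) = 0$ if there is none. Then $\rho(p_i) \to 0$ by \ref{PARLIFT}. By Lemma~\ref{LEMISOTOPY},
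\begin{equation}\label{EQRHO}
H^*(B(y,6s); \F_i) \stackrel{\sim}{\longrightarrow} H^*(B(y,r); \F_i) \qquad \text{for } \rho(y) < r \le 6s.
\end{equation}
We have $B(p_i,s) \subset B(y,6s) \subset B(p_i,r_p)$, and for large $i$ the restriction from the last ball to the first is an isomorphism. So $V_i$ restricts injectively to all the balls in (\ref{EQRHO}).

Suppose that $\inf \rho = 0$ on $\overline{B}(p_i,s)$ for infinitely many $i$. For such an $i$, take a convergent sequence of points along which $\rho \to 0$. Every neighbourhood of its limit contains one of the balls in (\ref{EQRHO}). So $V_i$ embeds into the cohomology of the stalk at the limit, and we are in case 1.

Otherwise $\inf \rho > 0$ for all large $i$. Put $L_i = \rho(p_i)^{-1/2}$. Starting with $y = p_i$, replace $y$ by a point $y' \in B(y, L_i\rho(y))$ with $\rho(y') < \rho(y)/2$, as long as such a point exists. All points and balls that occur lie within $3\rho(p_i)^{1/2}$ of $p_i$, which is less than $s$ for large $i$. Hence the process stops at some point $y_i$. With $\rho_i = \rho(y_i)$ we have
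\[ y_i \to p, \qquad \rho_i \to 0, \qquad \rho \ge \rho_i/2 \ \text{ on } B(y_i, L_i\rho_i). \]

Pass to a subsequence along which $(\rho_i^{-1}X_i, y_i)$ converges. Every $y \in B(y_i, L_i\rho_i)$ has the $N$ old critical points, at distances at least $t$. It has a further one at a distance between $\rho_i/2$ and $6s \le t/2$. Since $L_i \to \infty$, every point of $Y$ has depth $N+1$. The last assertion follows from (\ref{EQBASIC}), from (\ref{EQRHO}) for $y = y_i$, and from \ref{PARSTALK}.
\end{proof}

\begin{LEMMA}\label{LEMSOUL}
In case 2 of Lemma~\ref{LEMRESCALE} there is a compact subset $P \subset Y$ with
\[ \dim P \le \dim Y - \dim X \qquad \text{and} \qquad H^*(P; \Psi^Y) \cong \up V_i. \]
\end{LEMMA}

\begin{proof}
The space $Y$ has nonnegative curvature. Take finitely many points $w^a \in X \setminus \{p\}$, each joined to $p$ by a unique shortest path, and points $w_i^a \to w^a$. Shortest paths from $y_i$ to $w_i^a$ converge to these paths in $X$. After rescaling they subconverge to rays in $Y$. By the monotonicity of comparison angles, the distance in $Y(\infty)$ between two of the rays is at least the angle at $p$ between the corresponding paths.

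The directions of unique shortest paths are dense in $\Sigma_p$. Comparing the cardinalities of $\varepsilon$-separated sets as $\varepsilon \to 0$, we find that if $\dim X \ge 1$, then $Y$ is noncompact and $\dim Y(\infty) \ge \dim X - 1$ (cf.\ \cite[\S 3]{SY00}).

If $Y$ is compact then $\dim X = 0$, and we take $P = Y$. Otherwise take $P$ as in Theorem~\ref{THMSOUL}, which gives the bound on its dimension. By Lemma~\ref{LEMLEVELS}, all restriction maps between the sets $\{d_P \le t\}$, $t > 0$, are isomorphisms on the cohomology of $\Psi^Y$. Letting $t \to 0$ identifies this cohomology with $H^*(P; \Psi^Y)$. As $t, R \to \infty$, these sets and the balls $\overline{B}(o,R)$ are cofinal in each other. The claim follows.
\end{proof}

\begin{PROP}\label{PROPFIN}
Consider any degeneration, a point $p \in X$ and points $p_i \to p$. Put $V_i = H^*(B(p_i,r_p); \F_i)$.
\begin{enumerate}
\item If $\F$ is uniformly bounded, then $\dim V_i$ is bounded for large $i$. Hence the stalks of $\Psi$ have finite-dimensional cohomology.
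\item If the $\F_i$ are concentrated in degree $0$, then for large $i$ the space $V_i$ vanishes in degrees above $n - \dim X$. Hence so does $\HH^*\Psi$.
\end{enumerate}
\end{PROP}

\begin{proof}
Suppose that one of the two statements fails. Among all degenerations, sequences $\F$ and points $p$ violating it, choose one with the greatest possible depth $N$. Pass to a subsequence along which $\dim V_i \to \infty$, respectively along which every $V_i$ is nonzero in one fixed degree above $n - \dim X$.

Case 1 of Lemma~\ref{LEMRESCALE} contradicts the hypothesis on $\F$, so we are in case 2. All points of $Y$ have depth $N+1$, so the statement in question holds at all of them.

For statement 1, this and (\ref{EQSTALK}) show that Lemma~\ref{LEMWILDER} applies to $\Psi^Y$. So restriction from $\overline{B}(o,3)$ to $\overline{B}(o,2)$ has finite rank. But it is an isomorphism between two copies of the infinite-dimensional space $\up V_i$, a contradiction.

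For statement 2, the cohomology sheaves of $\Psi^Y$ vanish above degree $n - \dim Y$. By Lemma~\ref{LEMSOUL}, the space $\up V_i$ vanishes above degree
\[ (n - \dim Y) + \dim P \le n - \dim X, \]
again a contradiction.
\end{proof}

\section{Constructibility}\label{SECCONSTR}

From now on $X$ is compact and $\F$ is uniformly bounded. We first show that $\Psi$ is constant along the central section $S$ of a canonical neighbourhood.

\begin{LEMMA}\label{LEMCANONICAL}
Let $K$ be a canonical neighbourhood, with the notation of Theorem~\ref{THMPERELMAN},~3. For a compact box $J \subset I$ and $0 \le b < a$, put
\[ K(J,b) = \{ x \in K : f(x) \in J,\ u(x) \le b \}. \]
Then $H^*(K(J,b); \Psi) \to H^*(\Psi_s)$ is an isomorphism for every $s \in S \cap K(J,b)$.
\end{LEMMA}

\begin{proof}
Choose an open box $I_1 \supset J$ with closure in $I$, and numbers $b < b_1 < b_2 < a$. Extend $f$ and $h$ as in \ref{PARLIFT}, and extend $u$ by the formula $u = H \circ f - h$. Choose an open neighbourhood $O \subset Z$ of the compact set $K(\overline{I}_1, b_2)$ such that $\overline{O} \cap X \subset K$ and such that $f$ and $u$ are defined on $\overline{O}$.

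The compact set $\{ z \in \partial O : f(z) \in \overline{I}_1,\ u(z) \le b_2 \}$ misses $X$. After discarding finitely many indices it is empty, so $\{ z \in O : f(z) \in \overline{I}_1,\ u(z) \le b_2 \}$ is compact. This gives the properness of the two maps used below.

For an open box $I' \subset I_1$ and $0 < c \le b_1$ put
\[ U(I',c) = \{ z \in O : f(z) \in I',\ u(z) \le c \}. \]
We claim that, for fixed $I'$ and $c$ and for large $i$, both restriction maps
\begin{equation}\label{EQTWO}
H^*(U(I_1,b_1)_i; \F_i) \longrightarrow H^*(U(I_1,c)_i; \F_i) \longrightarrow H^*(U(I',c)_i; \F_i)
\end{equation}
are isomorphisms.

By \ref{PARLIFT}, for large $i$ the map $f$ is regular on $O_i \cap \{ f \in I_1,\ u < b_2 \}$, and $(f,h)$ is regular on the part where $u > c/2$. The maps $(f,h)$ and $(f,u)$ differ by a homeomorphism of the target. So $\F_i$ is trivial along the proper map
\[ (f,u): O_i \cap \{ f \in I_1,\ c/2 < u < b_2 \} \longrightarrow I_1 \times (c/2, b_2). \]
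By Lemma~\ref{LEMISOTOPY}, restriction from the preimage of $I_1 \times [c,b_1]$ to the preimage of $I_1 \times \{c\}$ is an isomorphism. The Mayer--Vietoris sequence then shows that the first map in (\ref{EQTWO}) is an isomorphism.

The restriction of $\F_i$ to $U(I_1,c)_i$ is trivial along the proper map $f: U(I_1,c)_i \to I_1$. At points with $u < c$ this holds because $f$ is regular. At points with $u = c$ it follows from the product structure for $(f,u)$. So the second map is an isomorphism by Lemma~\ref{LEMISOTOPY}.

Up to discarding finitely many indices, the sets $U(I',c)$ with $I' \supset J$ and $c > b$ form a basis of neighbourhoods of $K(J,b)$ in $Z$. Those with $f(s) \in I'$ and $c > 0$ form a basis of neighbourhoods of $s$. By (\ref{EQBASIC}) and (\ref{EQTWO}), restriction identifies both spaces in the statement with $\up H^*(U(I_1,b_1)_i; \F_i)$.
\end{proof}

\begin{PAR}\label{PARTHETA}
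Take $J$ to be a neighbourhood of $f(p)$ and $b > 0$, and shrink $K$ to the set $\{ f \in \operatorname{int} J,\ u < b \}$. Put $V = H^*(K(J,b); \Psi)$, which is finite-dimensional by Proposition~\ref{PROPFIN}. Restriction defines a morphism of graded sheaves
\[ \theta: V_K \longrightarrow \HH^*\Psi|_K \]
from the constant sheaf, which is an isomorphism at every point of $S$. All canonical neighbourhoods below are chosen in this way.
\end{PAR}

\begin{DEF}
A closed subset $E \subset X$ is {\bf transversal} if every regular map on an open subset $U \subset X$ restricts to an open map on $E \cap U$. The {\bf rank} of $E$ is the greatest $l$ such that some map to $\R^l$ is regular at some point of $E$. The empty set has rank $-1$.
\end{DEF}

The space $X$ itself is transversal. A transversal set is extremal, because an open function has no local minimum.

\begin{LEMMA}\label{LEMACCUMULATE}
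Let $K$ be a canonical neighbourhood. Let $T$ be a nonempty closed subset of $K \setminus S$ on which $(f,h)$ is an open map. Then $S$ lies in the closure of $T$.
\end{LEMMA}

\begin{proof}
The map $(f,u): T \to I \times (0,a)$ is open and proper, hence surjective. For $s \in S$, take points of $T$ over $(f(s),c)$ with $c \to 0$. By the properness of $(f,u)$ on $K$ they converge to $s$.
\end{proof}

\begin{LEMMA}\label{LEMSINGULAR}
Let $E$ be transversal and nonempty. Let $E' \subset E$ be the closed set of points having no neighbourhood in $E$ on which $\HH^*\Psi|_E$ is constant. Then $E'$ is transversal and has smaller rank than $E$.
\end{LEMMA}

\begin{proof}
Let $f$ be a map to $\R^l$ which is regular at $p \in E'$. We show by descending induction on $l$ that $f$ maps neighbourhoods of $p$ in $E'$ onto neighbourhoods of $f(p)$. For $l > \dim X$ there is nothing to prove. If $f$ can be complemented at $p$, the claim follows from the inductive hypothesis by projecting. Otherwise take a canonical neighbourhood $K$. It suffices to show that $S \subset E'$.

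If $E'$ meets $K \setminus S$, then $(f,h)$ is open on $E' \cap (K \setminus S)$ by induction. Lemma~\ref{LEMACCUMULATE} gives $S \subset E'$.

If not, then $\HH^*\Psi$ is locally constant on $E \cap (K \setminus S)$. Let $T$ be the set of points of $E \cap (K \setminus S)$ at which $\theta$ is not an isomorphism. A morphism between locally constant sheaves of finite rank has locally constant rank, so $T$ is open and closed in $E \cap (K \setminus S)$. In particular $(f,h)$ is open on $T$. The set $T$ is nonempty, since otherwise $\theta$ would be an isomorphism on all of $E \cap K$, contrary to $p \in E'$. By Lemma~\ref{LEMACCUMULATE}, every $s \in S$ is a limit of points of $T$. So $s \in E$. As $\theta$ is an isomorphism at $s$, the sheaf $\HH^*\Psi|_E$ is not constant near $s$. Thus $S \subset E'$ in this case too.

Finally, suppose that $l$ is the rank of $E$ and that a map $f$ to $\R^l$ is regular at a point $p \in E'$. Then $f$ is incomplementable at $p$, and $E$ misses $K \setminus S$. So $\theta$ is an isomorphism on $E \cap K$, contrary to $p \in E'$. Hence the rank of $E'$ is less than $l$.
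\end{proof}

\begin{PROP}\label{PROPCONSTR}
The complex $\Psi$ is constructible.
\end{PROP}

\begin{proof}
Starting with $E_0 = X$, put $E_{a+1} = E_a'$. By Lemma~\ref{LEMSINGULAR} this is a chain of transversal sets which ends with the empty set. The cohomology sheaves of $\Psi$ are locally constant of finite rank on each difference $E_a \setminus E_{a+1}$.

Let $T$ be the part of this difference on which they have prescribed ranks. It is open and closed in the difference. So $T \cup E_{a+1}$ is closed, and it is transversal because it agrees with $E_a$ near the points of $T$ and contains $E_{a+1}$. Thus $T$ is a difference of extremal subsets. The sets $T$ partition $X$, so every stratum lies in one of them.
\end{proof}

\section{Verdier duality}\label{SECDUAL}

\begin{PAR}\label{PARPAIRING}
Let $\omega = (\omega_{X_i})$ be the sequence of dualizing complexes, and put $\DD\F = (\DD\F_i)$. The traces $R\Gamma(X_i; \omega_{X_i}) \to k$ give a map
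\[ R\Gamma(X; \Psi(\omega)) = \KK \otimes_\Lambda \prod_i R\Gamma(X_i; \omega_{X_i}) \longrightarrow \KK. \]
By adjunction this is a morphism from $\Psi(\omega)$ to the dualizing complex $\omega_X$ over $\KK$. The functor $Rj_*$ is lax monoidal, so the evaluation maps induce a pairing
\[ \Psi(\DD\F) \otimes \Psi(\F) \longrightarrow \Psi(\omega) \longrightarrow \omega_X. \]
Its adjoint is a canonical morphism $\delta: \Psi(\DD\F) \to \DD\Psi(\F)$.
\end{PAR}

\begin{PROP}\label{PROPDUAL}
The morphism $\delta$ is an isomorphism.
\end{PROP}

\begin{proof}
We check this on the stalk at $x \in X$. Let $x_i \to x$ and $0 < r < r_x/2$, and put
\[ W_i = H_c^*(B(x_i,r); \F_i) = H^*(X_i, \{d_{x_i} \ge r\}; \F_i). \]
Apply (\ref{EQBASIC}) to $X$, and Lemma~\ref{LEMLEVELS} to $\{d_x \ge r\}$. The five lemma gives
\[ H_c^*(B(x,r); \Psi(\F)) = \up W_i, \]
and extension by zero is an isomorphism between these spaces for different $r$. By Verdier duality on $X$, therefore,
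\begin{equation}\label{EQDUAL1}
H^*((\DD\Psi(\F))_x) = (\up W_i)^\vee.
\end{equation}
The complexes $\DD\F_i$ are tame by \ref{PARTAME}. So (\ref{EQSTALK}) and Verdier duality on $X_i$ give
\begin{equation}\label{EQDUAL2}
H^*(\Psi(\DD\F)_x) = \up H^*(B(x_i,r); \DD\F_i) = \up (W_i^\vee).
\end{equation}

The pairing of \ref{PARPAIRING} is given by cup product and trace on each $X_i$. Hence $\delta_x$ is the natural map from (\ref{EQDUAL2}) to (\ref{EQDUAL1}). This map is an isomorphism if $\dim W_i$ is bounded on a set belonging to $\uu$, that is, if $\up W_i$ is finite-dimensional.

By Proposition~\ref{PROPFIN} and (\ref{EQSTALK}), the cohomology of $\Psi(\F)$ on $\overline{B}(x,r)$ is finite-dimensional. Restriction from $\{r/2 \le d_x \le 2r\}$ to the sphere $\{d_x = r\}$ is an isomorphism by Lemma~\ref{LEMLEVELS}, and has finite rank by Lemma~\ref{LEMWILDER}. So the cohomology on the sphere is finite-dimensional as well. The exact sequence of the pair shows the same for $H_c^*(B(x,r); \Psi(\F))$.
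\end{proof}

\begin{MAIN}\label{MAINTHM}
Let $X_i$ be compact Alexandrov spaces of dimension at most $n$ converging to a compact space $X$. Let $\F_i$ be a uniformly bounded sequence of constructible complexes on the $X_i$.
\begin{enumerate}
\item For $x_i \to x$ and all sufficiently small $r$ we have
\[ H^*(\Psi(\F)_x) = \up H^*(B(x_i,r); \F_i), \qquad H^*(X; \Psi(\F)) = \up H^*(X_i; \F_i). \]
\item $\Psi(\F)$ is constructible for the stratification of $X$ by extremal subsets.
\item There is a canonical isomorphism $\Psi(\DD \F) \cong \DD \Psi(\F)$.
\item If the $\F_i$ are concentrated in degree $0$, then $\Psi(\F)$ is concentrated in the degrees $0, \dots, n - \dim X$.
\end{enumerate}
\end{MAIN}

\begin{proof}
The $\F_i$ are tame by \ref{PARTAME}. Part 1 is (\ref{EQSTALK}) together with (\ref{EQBASIC}) for $C = X$. Parts 2, 3 and 4 are Propositions~\ref{PROPCONSTR}, \ref{PROPDUAL} and \ref{PROPFIN}, respectively.
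\end{proof}

The complex does depend on $\uu$, since two unrelated sequences with the same limit can be interleaved. For the dimensions of its stalks, passing to a subsequence removes this dependence.

\begin{COR}\label{CORSUBSEQ}
There is one subsequence along which, for all $x \in X$, all $x_i \to x$, all $r \in (0,r_x]$ and all $q$, the number $\dim H^q(B(x_i,r); \F_i)$ is eventually constant. Its eventual value depends only on $q$ and on the stratum containing $x$.
\end{COR}

\begin{proof}
Choose one point in each of the finitely many strata. By Proposition~\ref{PROPFIN} there is a subsequence along which the numbers in question are constant at these points. Let $x$ be any other point. By parts 1 and 2 of the main theorem, the numbers at $x$ converge, along every free ultrafilter on the subsequence, to the value at the chosen point of its stratum. So they are eventually equal to that value.
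\end{proof}

\section{Constructible functions}\label{SECFUN}

\begin{PAR}
A function $\varphi: X \to \mathbb{Z}$ is {\bf constructible} if it is constant on each stratum $W$. Its Euler integral and its dual are
\[ \int_X \varphi \, d\chi = \sum_W \varphi(W)\, \chi_c(W), \qquad (D\varphi)(x) = \sum_W \varphi(W)\, \chi_c(W \cap U_x), \]
where $U_x$ is a conical neighbourhood as in Theorem~\ref{THMPERELMAN},~4. A constructible complex $\G$ defines the constructible function $\chi_\G(x) = \chi(\G_x)$.
\end{PAR}

Alexandrov spaces need not be triangulable, so the following standard formulas require an argument.

\begin{LEMMA}\label{LEMEULER}
For a constructible complex $\G$ we have $\chi(X; \G) = \int_X \chi_\G \, d\chi$ and $\chi_{\DD\G} = D\chi_\G$.
\end{LEMMA}

\begin{proof}
Let $W = E \setminus E'$, where $E' \subset E$ are extremal, and let $\mathcal{L}$ be a local system of rank $e$ on $W$. We claim that
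\begin{equation}\label{EQEULER}
\chi_c(W; \mathcal{L}) = e\, \chi_c(W).
\end{equation}
The extension of $\mathcal{L}$ by zero is tame and vanishes on $E'$. By Theorem~\ref{THMPERELMAN},~1 and Lemma~\ref{LEMISOTOPY}, it has no cohomology on $\{d_{E'} \le \varepsilon\}$ for small $\varepsilon$. Hence
\[ H_c^*(W; \mathcal{L}) = H^*(E \cap \{d_{E'} \ge \varepsilon\},\ E \cap \{d_{E'} = \varepsilon\}; \mathcal{L}). \]
If $E'$ is empty, the pair is $(E,\emptyset)$. Both members of the pair are compact and finite-dimensional, and they are locally contractible by Theorem~\ref{THMPERELMAN},~2 and 4. So they are compact ANRs, and they have the homotopy type of finite complexes by West's theorem \cite{Wes77}. This proves (\ref{EQEULER}).

The first formula follows by additivity over the strata. For the second, the conical structure gives $H^*((\DD\G)_x) = H_c^*(U_x; \G)^\vee$. Each set $W \cap U_x \setminus \{x\}$ is the product of an open interval with a difference of extremal subsets of $\Sigma_x$. Now apply (\ref{EQEULER}) on $\Sigma_x$ and use additivity again.
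\end{proof}

\begin{COR}\label{CORALESKER}
Assume that the Alexandrov spaces $X_i$ are closed topological $n$-manifolds.
\begin{enumerate}
\item If they are oriented, or if $k$ has characteristic $2$, then $\DD\Psi(k) \cong \Psi(k)[n]$.
\item Along a subsequence, the limit $F(x) = \lim_i \chi(B(x_i,r))$ exists for all $x$, and is independent of $x_i \to x$ and of $r \in (0,r_x]$. The function $F$ is constructible and satisfies
\[ \int_X F \, d\chi = \lim_i \chi(X_i), \qquad\qquad DF = (-1)^n F. \]
\end{enumerate}
\end{COR}

\begin{proof}
Under the hypothesis of part 1 we have $\DD k_{X_i} = k_{X_i}[n]$, so the claim follows from part 3 of the main theorem. For part 2 take $k = \mathbb{F}_2$ and the subsequence of Corollary~\ref{CORSUBSEQ}. Then $F = \chi_{\Psi(k)}$ for every free ultrafilter on the subsequence. The two formulas follow from the main theorem, part 1 above, and Lemma~\ref{LEMEULER}.
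\end{proof}

\begin{EX}
Let $X_i \subset \R^4$ be the boundary of the $1/i$-neighbourhood of a segment $X$. The fibre is a $2$-sphere over the interior of $X$ and is contractible over the endpoints. So $\HH^0\Psi(k)$ is constant, and $\HH^2\Psi(k)$ is the constant sheaf on the open segment, extended by zero. Duality exchanges these two sheaves. The function $F$ equals $2$ in the interior and $1$ at the endpoints, and $DF = -F$. The bound $n - \dim X = 2$ of the main theorem is attained.
\end{EX}

\begin{EX}
The complex carries more information than the dimensions of its stalks. Collapse a three-dimensional lens space, with fundamental group of order $e$, to a segment by shrinking the orbits of the $2$-torus. The fibres are tori over the interior and circles over the endpoints, whatever $e$ is. The sheaf $\HH^1\Psi(k)$ is given by a plane together with two lines in it, namely the stalks at the endpoints. These lines coincide exactly when $e = 0$ in $k$.
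\end{EX}

\end{document}
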